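\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\begin{document}

\title{Refinable maps and locally $1$-connected compacta}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that refinable maps do not preserve local simple connectedness: the two-dimensional Menger compactum admits a refinable map onto a continuum which is not $LC^1$. By a theorem of Ford and Kozlowski, failure of $LC^1$ is the only way in which a refinable image of a finite-dimensional compact $ANR$ could fail to be an $ANR$. The domain and the range of our map are the limits of one sequence of polyhedra with respect to two different families of bonding maps.
\end{abstract}
\maketitle

\section{Introduction}

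All compacta in this paper are metric. Following Ford and Rogers \cite{fr}, a map $r\colon X\to Y$ between compacta is called \emph{refinable} if for every $\epsilon>0$ it is $\epsilon$-close to a surjection $X\to Y$ whose fibers have diameter less than $\epsilon$. A space is $LC^n$ if each neighborhood $U$ of each point contains a neighborhood $V$ of that point such that all maps $\mathbb S^k\to V$, $k\leq n$, are null-homotopic in $U$.

Refinable maps generalize uniform limits of homeomorphisms, and many properties pass from their domains to their ranges (see, for example, \cite{fr} and \cite{gr}). The main open question about them, which goes back to \cite{fr} and \cite{fk}, is whether a refinable image of a compact $ANR$ is an $ANR$. Ford and Kozlowski \cite{fk} proved that this is so when the domain is finite-dimensional and the range is assumed to be $LC^1$. Thus the difficulty lies in transferring local simple connectedness from the domain to the range.

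Our main result, Theorem \ref{main}, shows that this transfer fails in the class of $LC^1$-compacta: \emph{there is a refinable map from the two-dimensional Menger compactum $\mu^2$ onto a continuum which is not $LC^1$.} In particular, a refinable map defined on an $LC^1$-compactum need not be a $UV^1$-map. Since $\mu^2$ is not $LC^2$, the theorem does not settle the question for $ANR$'s. It shows that a positive solution would have to use the local connectedness of the domain in higher dimensions even to contract small loops in the range.

The example is obtained from inverse sequences. Valov \cite{v} described approximately locally $n$-connected compacta as limits of $LC^n$-compacta with $UV^n$ projections, and we use his results to recognize the domain. We construct polyhedra $P_k$ and two families of maps $p_k,q_k\colon P_{k+1}\to P_k$. The fibers of $p_k$ are simply connected, while $q_k$ adds a new copy of a fixed group $G$ at each step. The two families can be made compatible if $G$ is finitely presented and $G\cong G\times G$. Section 2 provides such a group and the facts about polyhedra which we need. Section 3 contains the construction, carried out for every $n\geq 1$ under a hypothesis which we verify for $n=1$.

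Recall that a non-empty compactum $A$ in the Hilbert cube is $UV^n$ if each neighborhood $U$ of $A$ contains a neighborhood $V$ of $A$ such that all maps $\mathbb S^k\to V$, $k\leq n$, are null-homotopic in $U$. A $UV^n$-map is a surjection between compacta whose fibers are $UV^n$. A compact polyhedron is $UV^n$ exactly when it is $n$-connected, and the limit of an inverse sequence of such polyhedra is $UV^n$. Below, all polyhedra are compact, $PL$ means piecewise linear, and $\mathbb I=[0,1]$.

It would be interesting to know whether an $LC^2$-compactum, or a locally contractible one, can have a refinable image which is not $LC^1$.

\section{Polyhedra and $UV^n$-maps}

We say that a map $f\colon A\to B$ between compacta is \emph{approximately $m$-invertible} if for every compactum $Z$ with $\dim Z\leq m$, every map $g\colon Z\to B$ and every $\epsilon>0$ there is a map $g'\colon Z\to A$ such that $f\circ g'$ is $\epsilon$-close to $g$. This property is preserved by compositions. We use the following known facts.
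\begin{itemize}
\item[(A)] A $UV^n$-map between $LC^n$-compacta induces isomorphisms of the homotopy groups in dimensions $\leq n$, and a $UV^n$-image of an $LC^n$-compactum is $LC^n$; see \cite[Theorems 5.3 and 5.4]{du} and \cite[Proposition 2.5]{v}.
\item[(B)] A $UV^n$-map between polyhedra is approximately $(n+1)$-invertible. For polyhedral $Z$ this is the usual lifting lemma, see \cite{la}. The general case follows by factoring $g$ approximately through the nerve of a fine cover of $Z$.
\item[(C)] The limit of an inverse sequence of polyhedra and $PL$ $UV^n$-maps is $LC^n$, and the limit projections are $UV^n$-maps.
\end{itemize}
To see (C), note first that, by (A), a composition of $PL$ $UV^n$-maps is a $UV^n$-map. So the fibers of the limit projections are limits of $n$-connected polyhedra. Then \cite[Theorem 3.1]{v}, applied to the sequence with its limit adjoined, shows that the limit is approximately locally $n$-connected. For metric compacta this property is equivalent to $LC^n$ by \cite[Theorem 2.7]{v}.

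\begin{lem}\label{lift}
If all bonding maps of an inverse sequence of compacta $A_k$ are approximately $m$-invertible, then so are the limit projections.
\end{lem}

\begin{proof}
Let $g_k\colon Z\to A_k$, where $\dim Z\leq m$, and let $\epsilon>0$. Choose successively maps $g_{j+1}\colon Z\to A_{j+1}$, $j\geq k$, such that the images of $g_{j+1}$ and $g_j$ in each $A_i$, $i\leq j$, are $2^{-j-2}\epsilon$-close. For each $i$ the images of the maps $g_j$ in $A_i$ converge uniformly. Their limits commute with the bonding maps and define the required lifting.
\end{proof}

The fiber product of two $PL$ maps with a common range is a polyhedron, and a pull-back of a $PL$ $UV^n$-map along a $PL$ map is again a $PL$ $UV^n$-map. We call two polyhedra \emph{$UV^n$-equivalent} if some polyhedron admits $PL$ $UV^n$-maps onto both of them. Fiber products show that this is an equivalence relation. It is the $PL$ form of the relation studied by Ferry \cite{fe}.

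The next lemma is a variant of a standard step in the construction of dimension-raising maps of Menger compacta, cf.\ \cite{dr}.

\begin{lem}\label{hat}
Let $\tau$ be a triangulation of a polyhedron $A$, let $S$ be its $(n+1)$-skeleton, and let
$$\widehat A=\{(x,y)\in A\times S: x \text{ and } y \text{ lie in a common closed simplex of }\tau\}.$$
Then the projections $\widehat A\to A$ and $\widehat A\to S$ are $PL$ $UV^n$-maps.
\end{lem}

\begin{proof}
For $x\in A$, the union $N(x)$ of the closed simplexes containing $x$ is a contractible subcomplex. The fiber of the second projection over $y$ is $N(y)$. The fiber of the first projection over $x$ is the $(n+1)$-skeleton of $N(x)$, which is $n$-connected.
\end{proof}

\begin{lem}\label{tietze}
Connected polyhedra with isomorphic fundamental groups are $UV^1$-equivalent.
\end{lem}

\begin{proof}
By Lemma \ref{hat}, we may assume that both polyhedra have dimension $\leq 2$. According to Whitehead \cite{w}, two finite connected $2$-complexes with isomorphic fundamental groups become simple homotopy equivalent after each of them is wedged with finitely many $2$-spheres. Collapsing such spheres to a point is a $PL$ $UV^1$-map. A simple homotopy equivalence is a finite sequence of elementary collapses and expansions, and an elementary collapse is realized by a $PL$ retraction whose fibers are points or arcs. The lemma follows by transitivity.
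\end{proof}

We now need a non-trivial finitely presented group isomorphic to its square. Finitely generated groups with this property were found by Tyrer Jones \cite{tj} and Meier \cite{me}. In \cite{pt} such groups are obtained as elementary matrix groups over a finitely generated ring isomorphic to its square. We follow the same route through rings, and we also use the idea, present in \cite{pt}, of separating the first term of a sequence from the remaining ones. In the ring below, each $d_a$ should be viewed as an infinite diagonal matrix. Finitely many relations force all of its entries to be central idempotents.

\begin{pro}\label{ring}
There is a non-zero finitely presented unital associative ring $R$ such that $R\cong R\times R$.
\end{pro}

\begin{proof}
In this proof $i,j\in\{0,1\}$, and $(a,b,c)$ runs over all orderings of $\{1,2,3\}$. The generators of $R$ are $s^a_i$, $t^a_i$, $e_{ab}=e_{ba}$ and $d_a$. For given $a,b$ we write $S_i=s^a_is^b_i$ and $T_i=t^a_it^b_i$. The relations, of which the first are those of Leavitt \cite{le}, are as follows:
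\begin{itemize}
\item[(1)] $t^a_is^a_j=\delta_{ij}$ and $s^a_0t^a_0+s^a_1t^a_1=1$;
\item[(2)] each of $s^a_i,t^a_i,d_a$ commutes with each of $s^b_j,t^b_j,d_b,e_{bc}$;
\item[(3)] $e_{ab}=S_0T_0+S_1e_{ab}T_1$;
\item[(4)] $d_a^2=d_a$;
\item[(5)] $e_{ab}d_a=d_be_{ab}$.
\end{itemize}

To see that $R\neq 0$, consider the free abelian group on the set of triples of infinite binary sequences. Let $s^a_i$ place the digit $i$ in front of the $a$-th sequence. Let $t^a_i$ delete the first digit of the $a$-th sequence if this digit is $i$, and send the triple to $0$ otherwise. Let $e_{ab}$ fix the triples whose $a$-th and $b$-th sequences begin with the same, possibly infinite, number of ones, and send the other triples to $0$. Together with $d_a=0$, these operators satisfy (1)--(5).

Write $e=e_{ab}$. It follows from (1)--(3) that
$$T_0e=T_0,\qquad eS_0=S_0,\qquad T_1e=eT_1,\qquad eS_1=S_1e,$$
and that $t^a_it^b_je=0=es^a_is^b_j$ for $i\neq j$. Multiplying (5) by $T_0$ on the left and by $s^a_1s^b_0$ on the right, we get $t^a_0d_as^a_1=0$. Multiplying it by $t^a_0t^b_1$ on the left and by $S_0$ on the right, we get $t^b_1d_bs^b_0=0$. Hence, for every $a$,
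\begin{equation}\label{split}
d_a=s^a_0z_at^a_0+s^a_1d'_at^a_1,\quad\text{where } z_a=t^a_0d_as^a_0 \text{ and } d'_a=t^a_1d_as^a_1.
\end{equation}
By (4) and \eqref{split}, $z_a$ and $d'_a$ are idempotents. Multiplying (5) by $T_i$ on the left and by $S_i$ on the right, for $i=0$ and $i=1$, we obtain
$$z_a=z_b\qquad\text{and}\qquad e_{ab}d'_a=d'_be_{ab}.$$
Denote the common value of the $z_a$ by $z$. By (2), $z_a$ commutes with $s^b_j$, $t^b_j$, $d_b$ and $e_{bc}$. As $(a,b,c)$ is arbitrary, $z$ is central in $R$. Moreover, the relations (1)--(5) remain true when each $d_a$ is replaced by $d'_a$.

Let $R'=R[u]/(u^2-u)$, where $u$ is a central variable, so that $R'\cong R\times R$. By the previous paragraph, there is a homomorphism $\alpha\colon R'\to R$ which fixes the generators $s^a_i,t^a_i,e_{ab}$ and satisfies $\alpha(u)=z$ and $\alpha(d_a)=d'_a$. Conversely, consider the elements $D_a=s^a_0ut^a_0+s^a_1d_at^a_1$ of $R'$. They satisfy (2) and (4) in place of the $d_a$. They also satisfy (5), because
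$$eD_a=uS_0T_0+S_1ed_aT_1=uS_0T_0+S_1d_beT_1=D_be.$$
So there is a homomorphism $\beta\colon R\to R'$ fixing $s^a_i,t^a_i,e_{ab}$ with $\beta(d_a)=D_a$. By \eqref{split}, $\alpha\beta$ is the identity. Finally, $\beta\alpha(u)=t^a_0D_as^a_0=u$ and $\beta\alpha(d_a)=t^a_1D_as^a_1=d_a$. Thus $\alpha$ is an isomorphism.
\end{proof}

\begin{cor}\label{square}
There is a connected polyhedron $K$ with $\pi_1(K)\neq 1$ which is $UV^1$-equivalent to $K\times K$.
\end{cor}

\begin{proof}
Let $R$ be the ring from Proposition \ref{ring} and let $G=\mathrm{St}_5(R)$ be its Steinberg group. It has generators $x_{ij}(v)$, where $v\in R$ and $i,j\leq 5$ are distinct, and relations
\begin{gather*}
x_{ij}(v)x_{ij}(w)=x_{ij}(v+w),\\
[x_{ij}(v),x_{jk}(w)]=x_{ik}(vw)\quad\text{for } i\neq k,\\
[x_{ij}(v),x_{kl}(w)]=1\quad\text{for } j\neq k,\ i\neq l.
\end{gather*}
The group $G$ is non-trivial since it maps onto the group of elementary matrices. Krsti\'c and McCool \cite[Theorem 3]{km} proved that $\mathrm{St}_m(R)$ is finitely presented whenever $m\geq 4$ and $R$ is a finitely presented ring. So $G=\pi_1(K)$ for some connected polyhedron $K$.

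In $\mathrm{St}_5(R\times R)$, the relations show that $x_{ij}(v,0)$ commutes with $x_{kl}(0,w)$ for $(k,l)\neq(j,i)$. Hence it also commutes with $x_{ji}(0,w)=[x_{jk}(0,w),x_{ki}(0,1)]$, where $k\neq i,j$. Therefore the two coordinate inclusions define a homomorphism $G\times G\to\mathrm{St}_5(R\times R)$, which is inverse to the one induced by the projections. Since $R\cong R\times R$, we have $G\cong G\times G$, and Lemma \ref{tietze} applies.
\end{proof}

\section{Refinable images of Menger compacta}

A compactum has the \emph{disjoint $m$-cells property} if any two maps of $\mathbb I^m$ into it can be approximated by maps with disjoint images. By Bestvina's theorem \cite{be}, every $(n+1)$-dimensional, $n$-connected $LC^n$-compactum with the disjoint $(n+1)$-cells property is homeomorphic to the Menger compactum $\mu^{n+1}$.

\begin{thm}\label{general}
Let $n\geq 1$. Suppose that some connected polyhedron $K$ with $\pi_1(K)\neq 1$ is $UV^n$-equivalent to $K\times K$. Then $\mu^{n+1}$ admits a refinable map onto a continuum which is not $LC^1$.
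\end{thm}

\begin{proof}
Fix a polyhedron $W$ and $PL$ $UV^n$-maps $W\to K$ and $W\to K\times K$. We regard all polyhedra as subpolyhedra of Euclidean spaces, and assume that $0\in K$.

For a polyhedron $P$ with a given $PL$ function $t\colon P\to\mathbb I$, and a polyhedron $A$, let
$$P\otimes A=\{(y,t(y)a):y\in P,\ a\in A\}.$$
This is the fiber product over $\mathbb I$ of $P$ and the cone on $A$, so it is a polyhedron. We give it the function $(y,v)\mapsto t(y)$. Then $(P\otimes K)\otimes K=P\otimes(K\times K)$. A $PL$ $UV^n$-map $A\to B$ induces a $PL$ map $P\otimes A\to P\otimes B$, which is $UV^n$ because each of its fibers is either a point or a fiber of the given map. The projection $P\otimes K\to P$ has connected fibers and has the section $y\mapsto(y,0)$.

We construct polyhedra $P_k$, $k\geq 0$, with $PL$ functions $t\colon P_k\to\mathbb I$, and $PL$ $UV^n$-maps
$$\psi_k\colon P_{k+1}\to P_k\otimes K\quad(k\geq 0),\qquad p_k\colon P_{k+1}\to P_k\quad(k\geq 1).$$
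We denote by $q_k\colon P_{k+1}\to P_k$ the first coordinate of $\psi_k$, and the function on $P_{k+1}$ is always $t\circ q_k$. The maps will satisfy
\begin{equation}\label{comm}
q_{k-1}\circ p_k=q_{k-1}\circ q_k,\qquad k\geq 1.
\end{equation}
All $P_k$ will be connected, and we give each of them a path metric.

Let $P_0=\mathbb I$ with the identity function, let $P_1=P_0\otimes K$ be the cone on $K$, and let $\psi_0$ be the identity. Suppose that $P_k$ and $\psi_{k-1}$ are defined. Consider the diagram
$$P_k\longrightarrow P_{k-1}\otimes K\longleftarrow P_{k-1}\otimes W\longrightarrow P_{k-1}\otimes(K\times K)\longleftarrow P_k\otimes K.$$
The first map is $\psi_{k-1}$, the last one is its pull-back $(y,v)\mapsto(\psi_{k-1}(y),v)$, and the other two are induced by the maps defined on $W$. All four are $PL$ $UV^n$-maps commuting with the natural maps to $P_{k-1}$. The limit of the diagram, obtained by taking two fiber products, is a polyhedron $Z$ with $PL$ $UV^n$-maps $Z\to P_k$ and $Z\to P_k\otimes K$ which induce the same map $Z\to P_{k-1}$.

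Choose a triangulation $\tau_k$ of $P_k$ so fine that its simplexes, and their images under all the maps $p_j\circ\dots\circ p_{k-1}$, $1\leq j<k$, have diameter less than $1/k$. Let $\widehat{P_k}$ be the corresponding polyhedron from Lemma \ref{hat}, and put
\begin{equation}\label{next}
P_{k+1}=(Z\times_{P_k}\widehat{P_k})\times\mathbb I.
\end{equation}
The projection $P_{k+1}\to Z$ is a $PL$ $UV^n$-map. Composing it with $Z\to P_k$ and $Z\to P_k\otimes K$, we obtain $p_k$ and $\psi_k$ satisfying \eqref{comm}. This completes the induction.

Let $X=\varprojlim\{P_k,p_k\}$ and $Y=\varprojlim\{P_k,q_k\}$, with limit projections $\xi_k\colon X\to P_k$ and $\eta_k\colon Y\to P_k$. By \eqref{comm}, $q_{k-1}\circ q_k\circ\xi_{k+1}=q_{k-1}\circ\xi_k$. So there is a map $r\colon X\to Y$ such that
\begin{equation}\label{defr}
\eta_{k-1}\circ r=q_{k-1}\circ\xi_k,\qquad k\geq 1.
\end{equation}
By (C), $X$ is $LC^n$ and the $\xi_k$ are $UV^n$-maps. The maps $q_k$ have connected fibers. So, by (C) with $n=0$, $Y$ is a locally connected continuum and the $\eta_k$ are monotone surjections.

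\smallskip
\textit{Claim $1$. All the maps $\xi_k$, $\eta_k$ and $\psi_k\circ\eta_{k+1}$ are approximately $(n+1)$-invertible.}

\smallskip
The maps $p_k$ and $\psi_k$ have this property by (B). So does $q_k$, since the projection $P_k\otimes K\to P_k$ has a section. It remains to apply Lemma \ref{lift}.

\smallskip
\textit{Claim $2$. $X$ is homeomorphic to $\mu^{n+1}$.}

\smallskip
Since $P_1$ is contractible, $X$ is $n$-connected by (A). Consider the composition of $\xi_{k+1}$ with the projections of $P_{k+1}$ to $\widehat{P_k}$ and then to the $(n+1)$-skeleton of $\tau_k$. If two points have the same image under this map, then their images under $\xi_k$ lie in intersecting simplexes of $\tau_k$. Hence their images under $\xi_j$ are $2/k$-close for all $j\leq k$. Thus $X$ has maps with arbitrarily small fibers into polyhedra of dimension $\leq n+1$, and $\dim X\leq n+1$.

Let $g_0,g_1\colon\mathbb I^{n+1}\to X$. Replace the last coordinate of $\xi_{k+1}\circ g_i$ in \eqref{next} by the constant $i$. This does not change its composition with $p_k$. By Claim 1, the two resulting maps have approximate liftings to $X$. If $k$ is large and the liftings are accurate enough, they have disjoint images and are as close to $g_0,g_1$ as we wish. So $X$ has the disjoint $(n+1)$-cells property. Since $X$ is $LC^n$, the usual Baire category argument then gives an embedding of $\mathbb I^{n+1}$ in $X$. Hence $\dim X=n+1$, and Bestvina's theorem applies.

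\smallskip
\textit{Claim $3$. The map $r$ is refinable.}

\smallskip
Let $\epsilon>0$. Take $k$ so large that the fibers of $\xi_k$ and $\eta_{k-1}$ have diameter less than $\epsilon$. By compactness, there is $\delta>0$ such that:
\begin{itemize}
\item[(i)] any two points of $X$ with $8\delta$-close images under $\xi_k$ are at distance less than $\epsilon$;
\item[(ii)] if $w,w'\in P_k$ are $4\delta$-close, then any two points of $Y$ which $\eta_{k-1}$ sends to $q_{k-1}(w)$ and $q_{k-1}(w')$ are at distance less than $\epsilon$.
\end{itemize}
It suffices to find a surjection $f\colon X\to Y$ such that $\eta_k\circ f$ is $4\delta$-close to $\xi_k$. Indeed, the fibers of $f$ then have diameter less than $\epsilon$ by (i), and $f$ is $\epsilon$-close to $r$ by (ii) and \eqref{defr}.

By the Hahn--Mazurkiewicz theorem, $Y$ is covered by paths $\omega_1,\dots,\omega_m$ whose images under $\eta_k$ have diameter less than $\delta$. Choose distinct points $x_i\in X$ with $\xi_k(x_i)$ within $\delta$ of $\eta_k(\omega_i(0))$. Compose $\xi_k$ with a self-map of $P_k$ which is close to the identity and is constant near each of the points $\xi_k(x_i)$. We obtain a map $g\colon X\to P_k$ which is $\delta$-close to $\xi_k$ and is constant on pairwise disjoint closed neighborhoods $B_i\neq X$ of the points $x_i$. We may assume that each $\xi_k(B_i)$ has diameter less than $\delta$.

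The map $g$ factors through the compactum obtained from $X$ by collapsing each $B_i$ to a point. This compactum has dimension $\leq n+1$ by the countable sum theorem. So Claim 1 provides a map $f_0\colon X\to Y$, constant on each $B_i$, such that $\eta_k\circ f_0$ is $2\delta$-close to $\xi_k$.

Let $O_i$ be the open $3\delta$-ball about $\xi_k(x_i)$. It is connected and $\eta_k$ is monotone, so $\eta_k^{-1}(O_i)$ is a connected open subset of a locally connected continuum. Hence it is path connected. It contains both $f_0(x_i)$ and the path $\omega_i$. Take a path $\omega'_i$ in $\eta_k^{-1}(O_i)$ which starts at $f_0(x_i)$ and covers the image of $\omega_i$. Take also a function $u_i\colon X\to\mathbb I$ which vanishes outside the interior of $B_i$ and equals $1$ at $x_i$. Since $X$ is connected, $u_i(B_i)=\mathbb I$. Define $f=\omega'_i\circ u_i$ on $B_i$, and $f=f_0$ elsewhere. Then $f$ is continuous and surjective, and $\eta_k\circ f$ is $4\delta$-close to $\xi_k$.

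\smallskip
\textit{Claim $4$. $Y$ is not $LC^1$ at any point of the non-empty open set $U=\eta_0^{-1}((0,1])$.}

\smallskip
For each $k$ there is a continuous map $\lambda_k\colon U\to K$ determined by
$$\psi_k(\eta_{k+1}(y))=\bigl(\eta_k(y),\,\eta_0(y)\lambda_k(y)\bigr).$$
Let $y\in U$ and let $V\subset U$ be a neighborhood of $y$. Choose $k$ and an open set $O\subset P_k$ with $y\in\eta_k^{-1}(O)\subset V$. Take an essential loop $\gamma\colon\mathbb S^1\to K$. By Claim 1, there is a loop $\gamma'\colon\mathbb S^1\to Y$ such that $\psi_k\circ\eta_{k+1}\circ\gamma'$ is arbitrarily close to the loop
$$s\mapsto\bigl(\eta_k(y),\,\eta_0(y)\gamma(s)\bigr)$$
in $P_k\otimes K$. If the approximation is close enough, then $\gamma'$ lies in $V$ and $\lambda_k\circ\gamma'$ is homotopic to $\gamma$. Since $\lambda_k$ is defined on all of $U$, the loop $\gamma'$ is not null-homotopic in $U$. This proves Claim 4 and the theorem.
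\end{proof}

Combining Corollary \ref{square} with Theorem \ref{general} for $n=1$, we obtain our main result.

\begin{thm}\label{main}
There is a refinable map from the Menger compactum $\mu^2$ onto a continuum which is not $LC^1$.
\end{thm}

\begin{cor}
A refinable map defined on a two-dimensional $LC^1$-compactum need not be a $UV^1$-map. Its range need not be approximately locally $1$-connected, or weakly locally $1$-connected, in the sense of \cite{v}.
\end{cor}

\begin{proof}
The first assertion follows from Theorem \ref{main} and (A). The second follows because both properties are equivalent to $LC^1$ for metric compacta \cite[Theorem 2.7]{v}.
\end{proof}

\end{document}
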